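# Random-Turn Hex and the Exponent 3/2

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION.

**Overview.** In Random-Turn Hex, Black and White each try to join two opposite sides of an $L\times L$ rhombus of hexagons, and a fair coin decides who places each stone. Peres, Schramm, Sheffield, and Wilson [14] showed that both players should choose a hexagon that is most likely to be pivotal when the board is completed at random. If the players break ties by a common rule, they always want the same hexagon, and the coin only decides its color. The game is then an algorithm that queries the sites of a critical percolation configuration until the crossing is decided.

From this, the authors of [14] deduced that the expected length of the game is at least $L^{3/2+o(1)}$. Their simulations put the exponent between $1.5$ and $1.6$, leaving open whether $3/2$ is the truth. We show that it is not.

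**Theorem 1.1.** *There are constants $c,C>0$ such that every adaptive, possibly randomized, algorithm making at most $L^{3/2+c}$ queries on the $L\times L$ board satisfies*
$$E\Big[\big(P[\text{Black crosses}\mid\text{queries and answers}]-\tfrac12\big)^2\Big]\le CL^{-c}.$$
*In particular, optimally played Random-Turn Hex with common tie-breaking lasts more than $L^{3/2+c}$ turns with probability at least $1-4CL^{-c}$.*

The proof is by contradiction and gives no value for $c$. It does not determine the true exponent.

**Earlier work.** The bound in [14] rests on an inequality of O'Donnell and Servedio [13]. With the sharp arm estimates of [2], that inequality gives $cL^{3/2}$. Schramm and Steif [15] obtained the corresponding bound on revealment by Fourier analysis, and Köhler-Schindler and Steif [8] extended the inequality to local witnesses. To our knowledge no exponent above $3/2$ was known, either for the game or for general algorithms. Following an interface decides the crossing with $L^{7/4+o(1)}$ queries; see [4] for a survey.

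We borrow the hybrid argument of [12] in Lemma 2.1, the use of a cluster count as a test function from [1], and the John–Nirenberg iteration (see [5]) in Lemma 3.3. The effect of a near-critical bias on an explored set was studied, for interfaces, in [11].

**The idea.** The O'Donnell–Servedio inequality is an application of Cauchy–Schwarz. If its exponent were sharp, then three quantities would be comparable throughout a part of the algorithm's run: the number of queries, the sum of their influences, and the sum of their squared influences. Such an algorithm cannot leave an important region undecided (Section 3).

We then bias the coin in Black's favor along a fractal system of corridors (Section 4). Each query there drives Black's prospects upward, so the algorithm can afford to inspect only a few corridors. The fractal has too many entrances, and an important region stays undecided (Section 5).

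## 2. ALGORITHMS AND FOUR-ARM SITES.

**Notation and known estimates.** Sites of the triangular lattice have independent fair colors $\omega_x=\pm1$, with $+1$ black. Let $\partial_xg$ be half the change in $g$ when $x$ turns from white to black. For an algorithm, $P_t$ and $E_t$ refer to the conditional law after $t$ queries, which is a product measure. A query of $x$ at time $t$ changes $E_tg$ by $\omega_xE_t[\partial_xg]$. We often use the fact that, given the colors outside a set, the queries inside it form an algorithm on that set.

Squares and annuli are axis-parallel, $|Q|$ is the side of $Q$, and $3Q$ is its concentric triple. Let $\mathcal A(x,r)$ be the event that four arms of alternating colors run from the neighbors of $x$ to sup-distance $r$; for $r\le2$ it is the sure event. Let $N_Q$ count the $x\in Q$ for which $\mathcal A(x,|Q|)$ holds. Besides the RSW, Harris, and BK inequalities, we use the following facts.

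**(F1)** Four alternating arms cross an annulus with radii $r<r'$ with probability $\asymp(r/r')^{5/4}$. This follows from [17], [2], and quasi-multiplicativity. The half-plane three-arm exponent is $2$ [10].

**(F2)** $\|N_Q\|_k\le C_k|Q|^{3/4}$ for every $k$ (compare [9]). Indeed, apply (F1) to disjoint annuli around groups of nearby sites. The probability that $k$ given sites are all counted is at most $C_k|Q|^{-5/4}\prod_e|e|^{-5/4}$, where $e$ runs over the edges of their minimal spanning tree. Now sum over trees.

**(F3)** Obtain $\omega^u$ from $\omega$ by resampling each site with probability $u$. Then
$$r^2\,P[\omega,\omega^u\in\mathcal A(x,r)]\le C\min\big(r^{3/4},\,u^{-5/3}r^{-1/2}\big).$$
This is (F1) combined with [18, Theorem 1.4], a form of the sharp noise sensitivity theorem of [3].

For an algorithm and a square $Q$, put
$$m_Q=\sum P_t[\mathcal A(x,|Q|)],$$
summed over the queries $x\in Q$, where $t$ is the time of the query. Thus $Em_Q$ is the expected number of queried sites counted by $N_Q$. Garsia's inequality [5] gives $\|m_Q\|_k\le k\|N_Q\|_k$.

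**Learning requires four-arm sites.** Consider a monochromatic crossing between two disjoint polygonal sets in a polygonal region, the four-arm event in an annulus, or a finite Boolean combination of these. Its dilation by $r$ is called a *standard event* at scale $r$.

**Lemma 2.1.** *Let $\mathcal E$ be a standard event at scale $r$, and let $d=r/M\in[1,r]$ be a power of $2$. If an algorithm has $Em_Q\le v\,d^{3/4}$ for all squares of side $d$, then*
$$E\max_t\big(P_t[\mathcal E]-P[\mathcal E]\big)^2\le C\big(M^2v+M^{-3/4}\big)^c,$$
*where $c,C>0$ depend only on the shape of $\mathcal E$.*

*Proof.* Let $g=1_{\mathcal E}$ and $v'=M^2v+M^{-3/4}$. Take a Whitney decomposition of the complement of the sides of the polygons. A pivotal site $x$ in a Whitney square $Q$ forces $\mathcal A(x,|Q|)$. It also forces an event $\mathcal H_Q$ outside $3Q$: three half-plane arms to a distance comparable with that of the nearest vertex, and one arm from there to distance $cr$. Hence
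$$\sum_{|Q|=d'}P[\mathcal H_Q]\le C(d'/r)^c.$$
Treating sites within $Cd$ of the sides separately, we see that the expected number of queried pivotal sites is at most $Cv'r^{3/4}$. Also $-\frac d{du}E[g(\omega)g(\omega^u)]=\sum_xE[\partial_xg(\omega)\partial_xg(\omega^u)]$, so integrating (F3) gives
$$\operatorname{Cov}(g(\omega),g(\omega^u))\le C(ur^{3/4})^{-c}.$$

Let $\tau$ be the final time. Let $\omega^{(j)}$ agree with $\omega$ on the first $\min(j,\tau)$ queried sites and with $\omega^u$ elsewhere. Given those queries, $\omega^{(j)}$ has the same law as $\omega$. It differs from $\omega^{(j+1)}$ only at the next queried site, and does so with probability $u/2$, independently of its other coordinates. Summing over $j$ gives
$$P[g(\omega^u)\ne g(\omega^{(\infty)})]\le Cuv'r^{3/4}.$$
The noise operator is positive semidefinite, so $E_\tau[g(\omega)g(\omega^{(\infty)})]\ge(E_\tau g)^2$. Therefore $\operatorname{Var}(E_\tau g)\le C(ur^{3/4})^{-c}+Cuv'r^{3/4}$. Choose $ur^{3/4}=(v')^{-1/2}$ and apply Doob's inequality. ∎

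**The price of four-arm sites.** Fix a small $m_0>0$. For $r=1,2,4,\dots$, let $T(r)$ be the least integer such that some algorithm making at most $T(r)$ queries has $Em_Q\ge m_0r^{3/4}$ for some square of side $r$. Then $T(1)=1$.

Fix a power $K$ of $2$ and $c_0>0$ so that every annulus of ratio $K$ and inner radius at least $2$ has four-arm probability at most $\frac12K^{-6/5}$, and circuit probability at least $2c_0$ for each color. Such an annulus is *fresh* at time $t$ if, under $P_t$, these probabilities are at most $K^{-6/5}$ and at least $c_0$, respectively.

**Lemma 2.2.** *If $m_0$ is small enough, then for each $N$ there are $\delta,C>0$ with the following property. Let $s$ be a power of $2$, and let $T_0(r)=T_0(1)r^\theta$, with $3/2\le\theta\le13/8$, satisfy $0<T_0\le T$ at all scales up to $s$. Then for every algorithm:*

*(a) Consider the consecutive concentric annuli with radii $2rK^j\le s/2$. With probability at least $1-C(r/s)^N$, at least $31/32$ of them are fresh at every time when each has received fewer than $\delta T_0(\text{its outer radius})$ queries.*

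*(b) Let $|Q|=s$, let $q$ be the number of queries so far in $3Q$, and let $\kappa\ge1$. With probability at least $1-C\kappa^{-N}$, at all times $m_Q\le\kappa s^{3/4}q/T_0(s)$. Consequently*
$$Em_Q\le Cs^{3/4}\big(Eq/T_0(s)\big)^{1/2}.\tag{2.1}$$

*Proof.* Let $H(p)$ be the following statement: for some $\delta\in(0,1)$, no algorithm making fewer than $\delta T_0(r')$ queries ends the freshness of an annulus of outer radius $r'\le s$ with probability more than $p$. We first show that, given $N$, the statement $H(p)$ for a small enough $p$ implies (a) and (b).

For each annulus, consider the largest conditional probability with which its freshness can be ended within its budget. A query affects at most one of these numbers and does not increase its mean, so their products are supermartingales. Thus $j$ specified annuli all fail with probability at most $p^j$. A union bound over sets of annuli gives (a).

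For (b), call a dyadic subsquare $b$ of $Q$ *busy* once $3b$ has received at least $\delta T_0(|b|)$ queries. Assign each query $x\in Q$ to the largest $b\ni x$ that is busy just after it. Such a square exists because $\delta T_0(1)<1$. Write $r=|b|$. At the time of the query, the annuli around $b$ satisfy the budget condition in (a).

Apply (a), with a larger $N$, to all $b$ with $r/s\le\kappa^{-1/5}$, and apply the moment bounds to all $m_b$. Except with probability $C\kappa^{-N}$, at every query assigned to any $b$,
$$P_t[\mathcal A(x,s)]\le C\kappa^{1/4}(r/s)^{9/8}P_t[\mathcal A(x,r)],$$
and every $b$ has $m_b\le\kappa^{1/4}(s/r)^{1/8}r^{3/4}$. There are at most $9q/(\delta T_0(r))$ busy squares of side $r$. Hence
$$m_Q\le C\kappa^{1/2}s^{3/4}\frac q{T_0(s)}\sum_r(r/s)^{7/4-\theta}.$$
This proves the first part of (b). Its case $N=2$ gives $Em_Q\le s^{3/4}(\kappa Eq/T_0(s)+C/\kappa)$, which implies (2.1).

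It remains to prove $H(p)$. An algorithm making fewer than $M^{-2}T_0(r')$ queries makes none if $r'<M$, and fewer than $T(r'/M)$ otherwise. So Lemma 2.1 applies with $v=m_0$. Choosing $M$ large and then $m_0$ small gives $H(p)$ for the value of $p$ needed for (2.1). This fixes $m_0$. Now (2.1) and Lemma 2.1 give $H(p)$ for every $p>0$. ∎

The rest of the paper proves the following result.

**Proposition 2.3.** *For some $\theta>3/2$ and $c>0$, we have $T(r)\ge cr^\theta$ at all scales.*

*Proof of Theorem 1.1 from Proposition 2.3.* We may assume that $\theta=3/2+2\beta\le13/8$. Suppose that the algorithm makes at most $L^{3/2+\beta}$ queries, and take $M\asymp L^{\beta/12}$. By (2.1), Lemma 2.1 applies to the Hex crossing with $v=CML^{-\beta/2}$. This gives the first assertion. The second follows because the conditional crossing probability is $0$ or $1$ once the game has ended. ∎

## 3. ALGORITHMS OF EXPONENT 3/2.

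Suppose from now on that Proposition 2.3 is false. Then there are $\theta_i\downarrow3/2$ and scales $R_i\to\infty$ such that $T(r)/r^{\theta_i}$, for $r\le R_i$, is smallest at $R_i$. We drop the index. Lemma 2.2 applies with $T_0(r)=T(R)(r/R)^\theta$. Limits in $i$ are taken along a fixed nonprincipal ultrafilter.

**A test function.** Choose an algorithm attaining $T(R)$, and a subsquare $S$ of side $R/4$ carrying at least $1/16$ of its $Em_Q$. Put $\Lambda=3S$. Let $-f$ be the number of black clusters of $\Lambda$ that join $\partial\Lambda$ to a site just outside $S$.

By RSW and BK, $\operatorname{Var}f\le C$. For $x\in S$ we have $\partial_xf\in\{0,\frac12,1\}$, and $\partial_xf>0$ exactly when four alternating arms join $x$ to $\partial\Lambda$. For a query $x\in S$ at time $t$, write $\Delta_x=E_t[\partial_xf]$.

Let $\mathcal B$ be an increasing and $\mathcal W$ a decreasing event on $S$. By Harris' inequality we can couple $\omega^-\le\omega\le\omega^+$, equal outside $S$, with laws $P_t[\cdot\mid\mathcal W]$, $P_t$, and $P_t[\cdot\mid\mathcal B]$. Suppose that on an event $O$, the configuration $\omega$ has four alternating arms from $S$ to $\partial\Lambda$ whose black pair is joined in $\omega^+$ and whose white pair is joined in $\omega^-$. Then $f(\omega^+)-f(\omega^-)\ge1_O$, so
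$$E_t[f\mid\mathcal B]-E_t[f\mid\mathcal W]\ge P_t[O].\tag{3.1}$$

**Windows.** A *window* $W$ specifies, for each $i$, an adapted process $W_t$ of unions of dyadic subsquares of $S$. The generation of these squares and the number of times $W_t$ changes must be bounded independently of $i$. A query of $x$ at time $t$ belongs to $W$ if $x\in W_t$. Windows form an algebra. Summing over the queries in $W$, we define the bounded, finitely additive measures
$$\nu_0(W)=\lim\frac{E\sum1}{T(R)},\qquad \nu_1(W)=\lim\frac{E\sum\Delta_x}{R^{3/4}},\qquad \nu_2(W)=\lim E\sum\Delta_x^2 .$$
The total mass of $\nu_1$ is at least $m_0/32$.

**Looking at a small square.** Fix a window $W$ and $\varepsilon>0$. Cut $S$ into dyadic squares $B$ of side $s=\rho R$, with $\rho$ small and independent of $i$.

Let $\chi$ be one less than the number of black clusters of $\Lambda\setminus3B$ joining $3B$ to $\partial\Lambda$, or $0$ if there are none. It bounds the oscillation of $f$ over colorings of $B$. Also $E\chi\le C\rho^{5/4}$, by (F1) and by RSW and BK in the innermost dyadic annulus.

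Let $\sigma$ be the first time that $E_t\chi\ge\varepsilon\rho^{3/4}$. Let $\sigma'$ be the next time $W$ changes, or the final time if it does not change again. Call $B$ *selected* if $\sigma<\infty$ and $B\subset W_\sigma$.

Inside $B$ we measure lengths in units of $s$, and numbers of queries in units of $T_0(s)$. We measure $f,\chi,\Delta_x$ in units of $\rho^{3/4}$, and $N_Q,m_Q$ in units of $s^{3/4}$. In these units, the *cost*, *influence*, and *variance* of a set of queries are their number, $s^{-3/4}\sum\Delta_x$, and $\sum\Delta_x^2$. A single query contributes nothing to the cost or to $m_Q$ in the limit. Put
$$\mathbf E[X]=\lim\rho^{3/2}\sum_BE[X_B;\ B\text{ selected}],$$
and let $\mathbf P$ be the corresponding finite measure. For queries made in selected squares during $[\sigma,\sigma')$, the $\mathbf E$-means of cost, influence, and variance are $\nu_0,\nu_1,\nu_2$.

Let $q_0$ be the cost in $3B$ before $\sigma$. For $\Gamma\ge0$ depending only on $3B$, we have
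$$\mathbf E[\chi]\le C,\qquad\mathbf E[\chi q_0]\le C\varepsilon,\qquad\mathbf E[\Gamma]\le C\varepsilon^{-1}\sup_{i,B}E[\Gamma].\tag{3.2}$$
The second bound holds because $E_t\chi<\varepsilon$ before $\sigma$ and there are at most $T(R)$ queries. The third holds because $\chi$ and $\Gamma$ are independent under $P_\sigma$. The first two bounds also hold when summed over all $B$, and the third when summed over all $B$ with $\sigma<\infty$.

A *region* $U$ is a finite disjoint union of squares in $B$ with dyadic corners, the same for all $B$ and $i$ after rescaling. Decompose each of its squares $Q$ into Whitney squares $Q'$, down to the lattice scale, and put $\Gamma_U=\sum N_{Q'}^2$. By (F2), $\|\Gamma_Q\|_k\le C_k|Q|^{3/2}$.

Let $\psi$ be the standard deviation, under $P_{\sigma'}$, of $E_{\sigma'}[f\mid\omega|_B]$. The next lemma says that little unfinished work remains in $B$ at time $\sigma'$.

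**Lemma 3.1.** *For each region $U$, as $\rho\to0$,*
$$\lim\rho^{3/2}\sum_BE\big[\psi\,(1+E_{\sigma'}\Gamma_U)^{1/2};\ \sigma<\infty\big]\longrightarrow0 .$$

*Proof.* The time $\sigma'$ is one of boundedly many stopping times $\tau$ that do not depend on $B$. Fix one, and consider the squares with $\sigma'=\tau$. Let $p_j$ be the $P_\tau$-probabilities of four arms in the consecutive annuli of ratio $K$ around $B$, out to a fixed fraction of $R$. Let $\Pi=\prod p_j$, so that $E\Pi\le C\rho^{6/5}$.

Under $P_\tau$, reveal the squares of side $s$ in $\Lambda$ in hierarchical random order: the children of each dyadic square are ordered uniformly at random. Each annulus is revealed entirely before $B$ with probability at least some $c>0$. Indeed, it suffices that an ancestor of $B$ in its hole come after boundedly many squares of the same size.

Let $D_B$ be the martingale increment of $f$ when $B$ is revealed. Its projection on $\omega|_B$ has norm $\psi$, and it vanishes unless all previously revealed annuli have four arms. By Cauchy–Schwarz, $\psi^2\le E_\tau[D_B^2]\prod_{j\text{ revealed}}p_j$. Averaging over the order with Jensen's inequality gives
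$$\rho^{3/2}\sum_BE[\psi^2\Pi^{-c}]\le C .$$
By Cauchy–Schwarz and (3.2), the terms with $\Pi<\rho^{1/5}$ contribute at most $C\rho^{c/10}\varepsilon^{-1/2}$. Independence gives $E[(1+E_\tau\Gamma_U)\Pi]\le C\rho^{6/5}$, so the other terms contribute at most $C\rho^{1/4}$. ∎

Let $\tau$ be a stopping time in $[\sigma,\sigma']\cup\{\infty\}$. Let $X=\sum\omega_x\Delta_x$, summed over the queries in $U$ during $[\tau,\sigma')$. If $h$ is a function of the colors in $U$, chosen at time $\tau$, then
$$\operatorname{Cov}_\tau(f,h)=E_\tau[Xh]+E_\tau[\operatorname{Cov}_{\sigma'}(f,h)].\tag{3.3}$$
Take $h=s^{-3/4}\sum_{Q'}\sum_x\omega_x1_{\mathcal A(x,|Q'|)}$, where $x$ runs over the sites of $Q'$ unqueried at time $\tau$. The left side of (3.3) then bounds the expected future influence in $U$. Each inner sum depends only on $3Q'$, so $\operatorname{Var}_th\le CE_t\Gamma_U$. By Lemma 3.1, the queries in $U$ during $[\tau,\sigma')$ satisfy
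$$\mathbf E[\text{influence}]\le C\big(\mathbf E[\text{variance}]\;\mathbf E[\Gamma_U;\tau<\infty]\big)^{1/2}+o(1).\tag{3.4}$$

We also have
$$\nu_1(W)\le C\sqrt\varepsilon+\mathbf E\big[\text{influence in $B$ during }[\sigma,\sigma')\big]+o(1).\tag{3.5}$$
For the queries before $\sigma$, use $\partial_xf\le\chi1_{\mathcal A(x,|B|)}$, apply (2.1) conditionally on the colors outside $3B$, and then use (3.2). For the queries from $\sigma'$ on, use the same $h$ and Lemma 3.1.

**Lemma 3.2.** *There is $C_0$ such that for every $\eta>0$ some window $W$ has $\nu_1(W)\ge1/C_0$ and, on all of its subwindows,*
$$\nu_0+\nu_2\le C_0\nu_1+\eta,\qquad\nu_1\le C_0\nu_2+\eta .$$

*Proof.* By (3.2), (3.4), and (3.5), every window satisfies $\nu_1\le C\sqrt\varepsilon+C\sqrt{\nu_2/\varepsilon}$ for all $\varepsilon$. Hence $\nu_1\le C\nu_2^{1/4}$.

Choose windows $W'$ and $W''$ on which $\nu_0+\nu_2-C_0\nu_1$ and $\nu_1-C_0\nu_2$, respectively, are nonnegative and within $\eta$ of their suprema. The required inequalities hold on every window disjoint from both. Moreover $\nu_1(W')\le C/C_0$ and $\nu_1(W'')\le CC_0^{-1/4}$. For large $C_0$, the complement of $W'\cup W''$ will do. ∎

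We use this window from now on. The symbol $o(1)$ denotes a quantity that, with the other parameters fixed, is as small as we please once $\eta$ and then $\rho$ are small enough.

**No region stays too important.** Given $k>2$, $g>0$, and $p\in(0,1)$, say that a region $U$ *overshoots* at time $t$ if $E_t[\Gamma_U^{k/2}]\le g^k$ and yet some event $\mathcal E$ on $U$ satisfies
$$P_t[\mathcal E]\ge p,\qquad\big|E_t[f\mid\mathcal E]-E_tf\big|>C_k\,g\,p^{-1/k}.$$

**Lemma 3.3.** *If $C_k$ is large enough, depending only on $k$ and $C_0$, then $\mathbf P[U\text{ overshoots during }[\sigma,\sigma']]=o(1)$.*

*Proof.* Let $\tau_0$ be the first overshoot, and start the martingale $X$ there. For $j\ge1$, let $\tau_j$ be the first time before $\sigma'$ at which the next query could make $|X|\ge2^jg$. Put $\pi_j=\mathbf P[\tau_j<\infty]$, and let $v_j$ be the $\mathbf E$-mean of the variance in $U$ during $[\tau_j,\sigma')$. Lemma 3.2, (3.4), and Hölder's inequality give
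$$v_j\le C\,\mathbf E[\Gamma_U;\tau_j<\infty]+o(1)\le Cg^2\pi_j^{1-2/k}\pi_0^{2/k}+o(1).$$
Kolmogorov's inequality gives $\pi_{j+1}\le2v_j/(4^jg^2)$. By induction, $\pi_j\le C2^{-jk}\pi_0+o(1)$ for each fixed $j$, with $C$ independent of $j$.

Apply (3.3) to $h=1_{\mathcal E}/P_{\tau_0}[\mathcal E]\le1/p$, and split according to whether $|X|\le gp^{-1/k}$. Bound the part where $\tau_j<\infty$, for a large fixed $j$, by $p^{-1}\sqrt{v_0\pi_j}$. With Lemma 3.1 we get
$$C_kgp^{-1/k}\pi_0\le\mathbf E[|X|h]+o(1)\le Cgp^{-1/k}\pi_0+o(1).$$
If $C_k>C$, this forces $\pi_0=o(1)$. ∎

Large steps are therefore rare: for each fixed $J$,
$$\mathbf P\big[\text{some query in $B$ during $[\sigma,\sigma')$ has }\Delta_x>1/J\big]=o(1).\tag{3.6}$$
To see this, cut $B$ into squares $b$ of side $z$, and take $k=4$, $p=1/2$, $g=c/J$, and $\mathcal E=\{\omega_x=1\}$. A large step forces some $b$ to overshoot or to have $E_t\Gamma_b^2>g^4$. By (3.2) and the maximal inequality, the latter has measure at most $Cz/(\varepsilon g^4)$, and $z$ is arbitrary.

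## 4. A FRACTAL WITH MANY ENTRANCES.

Put $\gamma=10^{-4}$. A chordal $\mathrm{SLE}_3$ curve splits a disk into Jordan domains $\Omega$ and $\Omega'$. Let $\phi:\mathbb D\to\Omega$ be conformal. Gwynne, Miller, and Sun [6, Theorem 1.1 and Corollaries 1.8, 1.9] show that almost surely:

- The set of $x\in\partial\mathbb D$ with $|\phi'((1-h)x)|=h^{-1/4+o(1)}$ as $h\to0$ has Hausdorff dimension $431/480$.
- The conformal maps onto $\Omega$ and $\Omega'$ are Hölder continuous away from the ends of the curve.
- $\int_I|\phi'((1-h)x)|^{3/2}|dx|=O(h^{-0.49})$ for each closed arc $I$ mapped into the curve minus its ends.

Fix one such curve. Frostman's lemma gives such an arc $I$, a compact set $F$ in its interior, and a probability measure $\mu$ on $F$ with
$$\mu(I')\le C|I'|^{431/480-\gamma}\ \text{ for all arcs }I',\qquad|\phi'((1-h)x)|\ge ch^{-1/4+\gamma}\ \text{ for }x\in F,\ 0<h<1 .$$

**Bays.** Place four small disjoint copies of the disk inside the unit square, one near each side, with $\Omega$ facing outward. Call the copies of $\Omega$ *bays*, and label them alternately black and white.

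In each bay fix a small square around $\phi(0)$, the *source*. Join it by a *channel*, through the circular part of $\partial\Omega$, to a thin frame along the boundary of the unit square. The channels are disjoint and stay away from the curves. Also fix a path from inside each $\Omega'$ to the center of the square, staying away from the bays, channels, and frame.

The *depth* of $\phi(w)$ is $1-|w|$, and points outside the bays have depth $0$. Whitney squares are dyadic, with side comparable to a fixed tiny multiple of the distance to the boundary.

**Entrances.** Let $n$ be large. Constants $c,C$ do not depend on $n$. Cut $I$ into arcs of length about $20/n$, and keep the even or the odd ones, whichever carry more of $\mu$. In each kept arc $I_j$ that meets $F$, choose $x_j\in F$, and put $\mu_j=n^{1/3}\mu(I_j)$.

*Entrance* $j$ is the Whitney square containing $\phi((1-1/n)x_j)$. The *base* of a bay is the union of the Whitney squares meeting the image of $\{|w|\le\frac12\}\cup[0,1-3/n]I$. By the integral bound above, $\sum|Q|^{3/2}\le C$ over these squares.

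In each bay we consider two events, both concerning paths of the bay's color.

- $\mathcal T_j$: a path in the base joins the source to $\phi(\{|w-x_j|\le10/n\})$.
- $\mathcal T_j'\subset\mathcal T_j$: a circuit surrounds the source in a fixed small annulus, and a path joins the source to entrance $j$. This path may use the base and the Whitney squares within hyperbolic distance $1/10$ of $\phi([1-4/n,1-1/n]x_j)$.

By Smirnov's theorem [16], the crossing probability of a conformal rectangle of extremal length $\ell\ge1$ tends to a limit $\asymp e^{-\pi\ell/3}$. Apply this to images of half-annuli centered at the $x_j$, using three disjoint ones for a pair. Together with RSW, it gives, on all fine enough lattices,
$$cn^{-1/3}\le P[\mathcal T_j']\le P[\mathcal T_j]\le Cn^{-1/3},\qquad P[\mathcal T_j\cap\mathcal T_l]\le Cn^{-2/3}|x_j-x_l|^{-1/3}.\tag{4.1}$$
Hence $\Sigma=\sum_j\mu_j1_{\mathcal T_j}$ satisfies $E\Sigma^2\le C$.

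**Corridors.** From entrance $j$, follow the conformal ray to $\phi(x_j)$, then a hyperbolic geodesic of $\Omega'$, and then the fixed path to the center. Cover this route by Whitney squares of $\Omega$ and $\Omega'$, and by squares of a fixed small size on the last part. Enlarge any square smaller than $n^{-21}$ to a dyadic square of about that size, and add the neighbors of each square. This is *corridor* $j$. By Hölder continuity it has $O(\log n)$ squares.

In each corridor choose a chain of $O(\log n)$ rectangles of bounded aspect ratio, each comparable in size to the squares it meets. We choose them so that long crossings of one color form a connected set that surrounds the entrance and meets the corresponding set from the opposite bay.

On the union of the tripled corridor squares define, at depth $h$,
$$\lambda=n^{9/16+\gamma}\min\big(n^{81},(nh)^{-9}\big),$$
and put $\lambda=0$ elsewhere. Then $\lambda$ vanishes on the bases, channels, and frame.

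Call a corridor square *private* if its triple reaches depth greater than $n^{-10}$. By Koebe's theorem, points within $Cn^{-21}$ of $\partial\Omega$ have depth less than $n^{-10}$. So private squares lie along the separated rays, their triples have bounded overlap, and at depth $h$ they have side at least $ch^{3/4+\gamma}$. It follows that $\lambda$ is comparable to a constant $\lambda_Q$ on each tripled corridor square $3Q$, and
$$|Q|\lambda_Q^{4/3}\ge cn^{\gamma/3},\qquad|Q|\lambda_Q^{1/3}\ge\begin{cases}cn^{-9/16-\gamma}&\text{if $Q$ is private,}\\ n^6&\text{otherwise.}\end{cases}\tag{4.2}$$

The *head* of corridor $j$ is the part of its tripled squares at depth at least $1/(4n)$. There $\lambda\asymp n^{9/16+\gamma}$. The squares used by $\mathcal T_j'$ meet $\{\lambda>0\}$ only in this head.

## 5. PLAY WITH A BIASED COIN.

Place the picture of Section 4 in each square $B$. We fix a large $n$, then a small $\varepsilon$, then a large integer $J$, and finally $\eta$ and $\rho$.

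**The starting position.** Let $O$ be the event that four alternating arms run from $\partial\Lambda$ to the four sources. Each arm has the color of its bay and uses, within $B$, only the frame and its own channel.

We use arm separation in the following form ([7], [10, Section 4]). For each $\beta>0$ there is an event $O'$, that four alternating arms from $\partial\Lambda$ arrive well separated at $\partial B$, which covers the corresponding four-arm event up to probability $\beta\rho^{5/4}$. Crossings of finitely many rectangles in $B$ extend such arms to the sources. The extension uses only the generalized FKG inequality, which holds for all product measures. So $P_t[O]\ge c_\beta P_t[O']$ whenever those crossings retain half their original probabilities.

By (3.5), Cauchy–Schwarz, and $\mathbf E[N_B^2\chi]\le C$, the four-arm event from $\partial B$ has $\mathbf P$-measure at least $c\rho^{3/4}$. Choose $\beta$ so that the same holds for $O'$, with a smaller $c$.

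Now deselect $B$ unless $q_0\le\sqrt\varepsilon$ and, at time $\sigma$, those crossings and all events in (4.1) have probabilities within a factor $2$ of the original ones. Apply (3.2), and apply (2.1) and Lemma 2.1 conditionally on the colors outside $3B$. They show that the part of $\mathbf E\chi$ thus discarded tends to $0$ with $\varepsilon$. Hence
$$\mathbf P[O]\ge c\rho^{3/4},\tag{5.1}$$
with $c$ independent of $n$. Lemmas 3.1–3.3, (3.2), and (3.6) remain valid.

**The bias.** For each selected $B$, separately, change the law from time $\sigma$ on: a queried site $x\in B$ gets a color of mean $\lambda(x)\Delta_x$. For a set $V\subset B$, summing over its queries since $\sigma$, define its *drift* $D(V)=\sum\lambda\Delta_x^2$ and its *energy* $\sum\lambda^2\Delta_x^2$. Its *activity* $\alpha(V)$ is its cost plus its variance. When the energy of a head reaches $1$, *switch it off* by setting $\lambda=0$ there.

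All bias ends at the time $\zeta$, which is the first of:

- the time $\sigma'$;
- the time when $P_t[O]\ge n^{3\gamma}\rho^{3/4}$;
- the first *accident*, as defined below.

Write $\tilde{\mathbf P}$ for the biased version of $\mathbf P$, and put $\mathbf P^*=\rho^{-3/4}\tilde{\mathbf P}[O\cap\cdot\,]$. The event $O$ depends only on unbiased sites, and one query at most doubles its probability. So for events $\mathcal E$ determined at time $\zeta$,
$$\mathbf P^*[\mathcal E]\le2n^{3\gamma}\,\tilde{\mathbf P}[\mathcal E].\tag{5.2}$$

For a quadruple $\mathbf j$ of entrances, one in each bay, let $U_{\mathbf j}$ be the region formed by the maximal squares among those used by its four events $\mathcal T'_j$ and its four corridors. These squares have $\sum|Q|^{3/2}\le C\log n$. Choose $C_2$ so that $n^{-4}$ times the product of the halved crossing probabilities of the rectangles in any two corridors exceeds $n^{-C_2}$. Fix $k>2C_2/\gamma$.

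For each corridor square $Q$, choose dyadic numbers $y\asymp\lambda_Q^{-4/3}$ and $z\asymp yn^{-8\gamma}$. By (4.2), $y\ll|Q|$. For each dyadic square $b\subset3Q$ of side $z$, let $Y$ be the concentric square of side $2y$. With $C_1$ a large constant, the accidents are as follows.

1. The likelihood ratio $Z_t$ of the biased law has changed by a factor of at least $2$ for the $J$th successive time, or the next query is in $B$ and has $\Delta_x>1/J$.
2. Some $Y$ overshoots with $(g,p)=(n^\gamma|Y|^{3/4},c_0)$, or some $U_{\mathbf j}$ overshoots with $(g,p)=(n^{2\gamma},n^{-C_2})$.
3. A square $V$, either some $Y$ or a square of some $U_{\mathbf j}$, has energy at most $2$ and $E_t[\Gamma_V^{k/2}]>(n^\gamma|V|^{3/4})^k$.
4. Some $Y$ has energy at most $2$, and either the conclusion of Lemma 2.2(a) fails around $b$ between scales $z$ and $y$, or that of Lemma 2.2(b) fails for $b$ with $\kappa=n^\gamma$.
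5. A corridor rectangle meets only corridor squares of activity less than $n^{-C_1}$, but its crossing probability in some color has dropped below half the original value.

We claim that
$$\mathbf P^*[\text{an accident occurs by time }\zeta]\le n^{-2}.\tag{5.3}$$

First, the compensator of $E_tf$ under the bias is $D(B)$. The maximum and minimum of $f$ over colorings of $B$ depend only on unbiased sites and differ by at most $\chi$. Hence
$$\tilde{\mathbf E}\,D(B)\le\mathbf E\chi\le C.\tag{5.4}$$
So the mean energy is at most $C\max\lambda$. The drift and quadratic variation of $\log Z$ are bounded by a constant times the energy, so $J$ changes of $Z$ have measure at most $C(\max\lambda)/J$. Since $Z\le4^J$, the rest of items 1 and 2 has measure $o(1)$, by (3.6) and Lemma 3.3. Now use (5.2).

For items 3–5, generate each color from its own uniform random variable, and condition on the variables outside the square or rectangle concerned. This fixes $\chi$, which dominates $\rho^{-3/4}1_O$. What remains is an algorithm with biased coins of bounded energy, so its likelihood ratio has bounded second moment. Thus an event having probability at most $p$ for every fair algorithm has $\mathbf P^*$-measure at most $C\sqrt p$.

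There are polynomially many events in items 3 and 4. By (F2) and Lemma 2.2, we can take $p$ smaller than any fixed power of $1/n$ for each. For item 5, (2.1) and Lemma 2.1 give $p\le n^{-10}$ once $C_1$ is large and $\sqrt\varepsilon\le n^{-C_1}$. This proves (5.3).

The comparisons of Lemma 3.2 survive the bias. For the queries in any region, up to any stopping time not exceeding $\zeta$,
$$\tilde{\mathbf E}[\text{activity}]\le C\min\big(\tilde{\mathbf E}[\text{influence}],\ \tilde{\mathbf E}[\text{variance}]\big)+o(1).\tag{5.5}$$
Indeed, sort the queries by the dyadic size of $Z$ at its last change by a factor $2$. Each class is a subwindow of $W$ on which $Z$ is constant up to an absolute factor, and the number of classes depends only on $J$.

**Entering a corridor is expensive.**

**Lemma 5.1.** *Let $Q$ be a corridor square. The event that $\alpha(Q)$ reaches $n^{-C_1}$ by time $\zeta$, before any head meeting $3Q$ is switched off, has $\tilde{\mathbf P}$-measure at most*
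$$Cn^{13\gamma}\,\frac{\tilde{\mathbf E}\,D(3Q)}{|Q|\lambda_Q^{1/3}}+n^{-5}.$$

*Proof.* Stop at $\zeta$ or when such a head is switched off. There are $\asymp|Q|/y$ disjoint concentric rings of width $2y$ in $3Q\setminus Q$. By (5.5), one of them has
$$\tilde{\mathbf E}\,\alpha(\text{ring})\le C\,\frac y{|Q|}\,\frac{\tilde{\mathbf E}D(3Q)}{\lambda_Q}+o(1).\tag{5.6}$$
Let $V'\supset Q$ be the square it surrounds, and let $V$ be the union of $V'$ and the ring. Stop also when $\alpha(V)$ reaches $n^{-13\gamma}y^{3/2}$. Until then $V$ has energy less than $1$, and its cost since time $0$ is at most $Cn^{-\gamma}z^{3/2}$.

Consider a square $b$ of side $z$ within $y/2$ of $V'$. Since no accident has occurred, $31/32$ of the annuli around $b$ are fresh. Apply (3.1) to the black and white circuit events in the outermost fresh annulus. Since $Y$ does not overshoot, four arms join the inner boundary of this annulus to $\partial\Lambda$ with $P_t$-probability at most $Cn^\gamma y^{3/4}\rho^{3/4}$. The fresh annuli inside it contribute a further factor $C(z/y)^{9/8}$. Hence, for $x\in b$,
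$$\Delta_x\le\min\big(Cn^{-2\gamma}z^{3/4},\ E_t\chi\big)\,P_t[\mathcal A(x,z)].$$
We also have $m_b\le Cn^\gamma z^{-3/4}\big(\alpha(3b)+\sqrt\varepsilon\big)$. Use the bound $E_t\chi$ for the first $Cn^\gamma z^{-3/4}\sqrt\varepsilon$ units of $m_b$, and the other bound for the rest. This gives
$$\tilde{\mathbf E}[\text{influence in }b]\le Cn^{-\gamma}\,\tilde{\mathbf E}\alpha(3b)+Cn^\gamma z^{-3/4}\sqrt\varepsilon .$$

Let $V_l$ be $V'$ enlarged by $lz$ on each side. Summing over $b$ and using (5.5), we get
$$\tilde{\mathbf E}\alpha(V_l)\le Cn^{-\gamma}\,\tilde{\mathbf E}\alpha(V_{l+1})+n^C\sqrt\varepsilon+o(1).$$
Also $\tilde{\mathbf E}\alpha(V)\le C$, by (5.4) and (5.5). A bounded number of iterations gives $\tilde{\mathbf E}\alpha(V')\le n^{-C_1-5}$.

So, outside a set of measure $n^{-5}$, we have $\alpha(V')<n^{-C_1}$ when we stop. For large $C_1$, the event in the lemma then requires the ring to have activity at least $\frac12n^{-13\gamma}y^{3/2}$. Apply Markov's inequality to (5.6), and recall that $y^{1/2}\asymp\lambda_Q^{-2/3}$. ∎

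**The contradiction.**

*Proof of Proposition 2.3.* Call an entrance *spoiled* if, by time $\zeta$, its head is switched off or some corridor square meeting its corridor has activity at least $n^{-C_1}$. Only $O(\log n)$ squares are involved, since corridor squares that meet have comparable sizes.

A head is switched off with measure at most $Cn^{9/16+\gamma}\tilde{\mathbf E}D(\text{head})$. By Lemma 5.1, (4.2), (5.4), and the bounded overlap of private squares, the $\tilde{\mathbf E}$-mean number of spoiled entrances is at most $Cn^{9/16+14\gamma}$. Therefore, by (5.2),
$$\mathbf E^*\sum_{j\text{ spoiled}}\mu_j\le Cn^{3\gamma}\,n^{1/3-431/480+\gamma}\,n^{9/16+14\gamma}=Cn^{18\gamma-1/480},\tag{5.7}$$
which tends to $0$ as $n\to\infty$.

For a quadruple $\mathbf j$, let $\mathcal T_{\mathbf j}$ and $\mathcal T'_{\mathbf j}$ be the intersections of the four corresponding events, and let $\mu_{\mathbf j}$ be the product of the four weights. Harris' inequality, with colors reversed in the white bays, gives
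$$P_\sigma[O\cap\mathcal T'_{\mathbf j}]\ge cn^{-4/3}P_\sigma[O].$$
Independence gives $P_\sigma[O\cap\mathcal T_{\mathbf j}]\le Cn^{-4/3}\rho^{3/4}E_\sigma\chi$.

The only biased sites that matter for $\mathcal T'_{\mathbf j}$ lie in four heads, of total energy at most $5$. Condition on the uniform variables outside these heads. The reciprocal of the remaining likelihood ratio has bounded mean under fair coins. By Cauchy–Schwarz, the biased conditional probability of $\mathcal T'_{\mathbf j}$ is therefore at least $c$ times the square of the fair one. Two more applications of Cauchy–Schwarz, with (5.1), give
$$\mathbf P^*[\mathcal T'_{\mathbf j}]\ge c\rho^{-3/4}\,\mathbf E\left[\frac{P_\sigma[O\cap\mathcal T'_{\mathbf j}]^2}{P_\sigma[O\cap\mathcal T_{\mathbf j}]}\right]\ge cn^{-4/3}.$$
Thus $\sum_{\mathbf j}\mu_{\mathbf j}\mathbf P^*[\mathcal T'_{\mathbf j}]\ge c$. Let $\Sigma_1,\dots,\Sigma_4$ be the sums $\Sigma$ for the four bays. Quadruples whose first entrance is spoiled contribute at most
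$$\Big(\mathbf E^*\sum_{j\text{ spoiled}}\mu_j\Big)^{1/2}\Big(\mathbf E^*\big[\Sigma_1\Sigma_2^2\Sigma_3^2\Sigma_4^2\big]\Big)^{1/2}.$$
The second factor is bounded, because the bases are disjoint and unbiased. The first is small by (5.7). The same applies to the other three bays. Since $\sum\mu_{\mathbf j}\le n^{4/3}$, some $\mathbf j$ satisfies
$$\mathbf P^*[\mathcal T'_{\mathbf j}\text{ holds and no entrance of $\mathbf j$ is spoiled}]\ge cn^{-4/3}.$$

Coins are fair after $\zeta$. So the event that $\mathcal T'_j$ holds while $P_\zeta[\mathcal T'_j]<n^{-2}$ has $\mathbf P^*$-measure at most $n^{-2}\mathbf E\chi\le Cn^{-2}$. With (5.3), we obtain an event $\mathcal G$, determined at time $\zeta$, with $\mathbf P^*[\mathcal G]\ge cn^{-4/3}$. On $\mathcal G$ there is no accident, the four entrances are unspoiled, and their events $\mathcal T'_j$ all have $P_\zeta$-probability at least $n^{-2}$.

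Let $\mathcal B$ be the event that the two black events $\mathcal T'_j$ hold and all rectangles of their corridors have black crossings. Define $\mathcal W$ likewise for white. Both are events on $U_{\mathbf j}$. On $\mathcal G$, both have $P_\zeta$-probability at least $n^{-C_2}$, by Harris' inequality. They join the black arms and the white arms of $O$, respectively. In our units, (3.1) gives
$$E_\zeta[f\mid\mathcal B]-E_\zeta[f\mid\mathcal W]\ge\rho^{-3/4}P_\zeta[O].\tag{5.8}$$

On $\mathcal G$ every square of $U_{\mathbf j}$ has energy at most $2$. As accident 3 has not occurred, Minkowski's inequality gives $E_\zeta[\Gamma_{U_{\mathbf j}}^{k/2}]\le n^{2\gamma k}$. As accident 2 has not occurred, the left side of (5.8) is at most $2C_kn^{2\gamma+C_2/k}<n^{3\gamma}$. So the bias was not ended by the growth of $P_t[O]$, and $\zeta=\sigma'$ on $\mathcal G$.

But then the left side of (5.8) is at most $2n^{C_2}\psi$, and Lemma 3.1 gives
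$$\mathbf P^*[\mathcal G]=\tilde{\mathbf E}\big[\rho^{-3/4}P_\zeta[O];\mathcal G\big]\le2n^{C_2}4^J\,\mathbf E\psi=o(1).$$
This contradicts $\mathbf P^*[\mathcal G]\ge cn^{-4/3}$. ∎

**Remark.** The choice of curve matters. About $n^{271/480}$ entrances of a bay are joined to its source, while the algorithm can spoil only about $n^{270/480}$. With $\mathrm{SLE}_{8/3}$, which describes the outer boundary of a percolation cluster, the dimension $431/480$ becomes $430/480$ and the two exponents coincide.

## 6. OPEN PROBLEMS.

The exponent of the length of Random-Turn Hex remains unknown, and we do not even know that it is below $2$. An explicit value of $c$ in Theorem 1.1 would also be of interest. For the best algorithm, the exponent now lies in $(3/2,7/4]$, and it is natural to ask whether the upper end can be excluded too. Finally, both our bound and that of [14] assume common tie-breaking, without which the game need not be a query algorithm for percolation. We do not know how to remove this assumption.
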